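\documentclass[a4paper]{article}
\usepackage{theorem,amsmath,amssymb}
\usepackage[small]{titlesec}

\theoremstyle{change}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}_{\rm fin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SSp}{\mathrm{Sp}}
\newcommand{\OF}{\mathfrak{o}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\mass}{{\rm mass}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}

\newtheorem{theorem}{Theorem.}[subsection]
\newtheorem{lemma}[theorem]{Lemma.}
\newtheorem{proposition}[theorem]{Proposition.}
\newtheorem{corollary}[theorem]{Corollary.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
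\end{center}

\begin{center}
{\Large Special Values of Zeta Functions and $2$-regular Fields of Arbitrary Degree}

\vspace{3ex}
\begin{minipage}{75ex}
{\sc Abstract.} Let $F$ be a totally real number field. The results of Deligne and Ribet give a lower bound for the power of $2$ in $\zeta_F(-1)$, and this bound is attained exactly when $F$ is $2$-regular. We prove that there are infinitely many totally real $2$-regular fields in every degree $n\geq2$. More precisely, if $\ell\equiv\pm3$ mod $8$ is a prime, then every finite extension of $\Q_\ell$ is of the form $F\otimes\Q_\ell$ with such an $F$. The proof uses a theta integral over a compact form of $\SSp_{2n}$. As an application we obtain, in every degree, infinitely many fields for which the exact power of $2$ in all the special values $\zeta_F(1-k)$ is known.
\end{minipage}
\end{center}

\section{Introduction}
Let $F$ be a number field with ring of integers $\OF_F$. The field $F$ is called \emph{$2$-regular} if it has only one prime above $2$ and the narrow class group of $\OF_F[\frac12]$ has odd order. The notion goes back to Gras and Jaulent \cite{GJ}; see \cite{BKO} and \cite[Proposition 4.12]{BO} for the equivalence of the various definitions. At the prime $2$, the arithmetic of a totally real $2$-regular field of degree $n$ is as simple as that of $\Q$. The $2$-part of $K_2(\OF_F)$ is $(\Z/2)^n$, the smallest group possible. The field is $2$-rational \cite{JN}, which here means that its maximal totally real pro-$2$-extension unramified outside $2$ is the cyclotomic $\Z_2$-extension. In particular, the conjectures of Leopoldt and Greenberg hold for it at $2$. The $2$-primary algebraic and hermitian $K$-theory of such fields has been computed in \cite{RO} and \cite{BKO}. We are interested in the question whether these fields exist in every degree, and whether each degree contains infinitely many of them.

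For quadratic extensions the question is answered by genus theory. By Browkin and Schinzel \cite{BS}, the real quadratic $2$-regular fields are $\Q(\sqrt2)$, $\Q(\sqrt\ell)$ and $\Q(\sqrt{2\ell})$, where $\ell\equiv\pm3$ mod $8$ is a prime. Berger \cite{Be} proved that each totally real $2$-regular field has infinitely many totally real $2$-regular quadratic extensions. This method multiplies the degree by powers of $2$, and it has to start from a known example, such as a suitable real cyclotomic field. It produces no field of odd degree.

A second method is to average over a family. Following the work of Bhargava and Varma \cite{BV} on cubic fields, Ho, Shankar and Varma \cite{HSV} considered fields of odd degree with $r_2$ complex places that are defined by binary forms. They showed that the mean size of the $2$-torsion of the narrow class group is at most $1+2^{-r_2}$, even if local conditions are imposed. For $r_2\geq1$ this yields infinitely many $2$-regular fields. For totally real fields the bound is $2$, which does not guarantee a single example. The corresponding bound of Siad \cite{Si} for monogenic fields is larger than $2$. To our knowledge, it was not known that totally real $2$-regular fields exist in every degree, and no infinite family was known in any fixed odd degree.

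A third method, going back to Hartung \cite{Ha}, uses that class numbers of quadratic fields occur in the Fourier coefficients of modular forms; see \cite{KO} and \cite{Wi}. In this paper we use modular forms for fields of arbitrary degree $n$. Let $B$ be the algebra of Hamilton quaternions over $\Q$, let $J$ be the space of hermitian $n\times n$ matrices over $B$, and let $G$ be the unitary group of $B^n$. For a Schwartz function $\Phi$ on the finite adelic points of $J$, consider the integral
\begin{equation}\label{introintegraleq}
 \Theta(z)=\int\limits_{G(\Q)\backslash G(\A)}\;\sum_{X\in J(\Q)}\Phi(g^{-1}Xg)\,e^{2\pi i\,\tr(X^2)z}\,dg=\sum_ta(t)e^{2\pi itz}.
\end{equation}
It has two properties that are important for us.
\begin{enumerate}
 \item If $X$ generates a field $F$ of degree $n$, then its centralizer in $G$ is the norm one group of a quaternion algebra over $F$. Hence the orbit of $X$ contributes a multiple of $\zeta_F(-1)$ to (\ref{introintegraleq}).
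 \item The value of $\Theta$ at a suitable cusp is the mass of $G$ times a local volume. The mass involves only the Riemann zeta function.
\end{enumerate}
Let $v$ denote the $2$-adic valuation, with $v(2)=1$. In Theorem \ref{thetatheorem} we combine these properties to obtain the following.

\vspace{1ex}
{\bf Theorem 1.}
\emph{Let $\ell\equiv\pm3$ mod $8$ be a prime, and let $E$ be an extension of $\Q_\ell$ of degree $n\geq2$ and residue degree $f$. Then $\Phi$ can be chosen in such a way that every $a(t)$ is a finite sum of numbers $2^{-n}|\zeta_F(-1)|$, with totally real fields $F$ satisfying $F\otimes\Q_\ell\cong E$, and such that
$$
 v(a(t))\leq-3-v(f)
$$
for at least one $t$.}

\vspace{1ex}
The main point is the choice of $\Phi$. Its support must be small enough to exclude all $X$ that do not generate a field of degree $n$, since these have larger centralizers and would contribute larger denominators. On the other hand, shrinking the support puts powers of $2$ into the local volume. We take $\Phi_\ell$ to be supported on a single orbit modulo a power of $\ell$. If $\ell\equiv\pm3$ mod $8$, then the size of this orbit cancels the power of $2$ in the denominator of the mass of $G$, except for the factor $2^{3+v(f)}$. Only a $2$-regular field can account for this factor. This leads to our main result, Theorem \ref{maintheorem}.

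\vspace{1ex}
{\bf Theorem 2.}
\emph{Let $\ell\equiv\pm3$ mod $8$ be a prime, and let $E$ be a finite extension of $\Q_\ell$. Then there exists a totally real $2$-regular number field $F$ with $F\otimes\Q_\ell\cong E$.}

\vspace{1ex}
The congruence condition cannot be dropped. If $\ell\equiv\pm1$ mod $8$, then the list of Browkin and Schinzel shows that the conclusion fails for $E=\Q_\ell(\sqrt\ell)$. By varying $\ell$ we obtain a special value result, which is Theorem \ref{specialvaluetheorem} below.

\vspace{1ex}
{\bf Theorem 3.}
\emph{For every $n\geq2$ there are infinitely many totally real number fields $F$ of degree $n$ which are $2$-regular and satisfy
$$
 \frac{\zeta_F(1-k)}{2^{n-1}\zeta(1-k)}\in\Z_2^\times\qquad\text{for all even }k\geq2.
$$
For large $x$, the number of such fields with discriminant at most $x$ is $\gg_nx^{1/(3n(n-1))}/\log x$.}

\vspace{1ex}
Together with \cite{HSV} and genus theory, this shows that every signature of degree at least $2$ contains infinitely many $2$-regular fields; see Corollary \ref{signaturecorollary}. Our method does not determine the Galois group of $F$ or the ramification index of $2$, and it does not give a positive proportion of fields.

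Several ideas in the proof are borrowed. Embeddings of totally real cubic rings into Jordan algebras were counted in terms of zeta values by Gross and Gan \cite{GG}, and related to theta series by Elkies and Gross \cite{EG}. The comparison of the denominator of a constant term with the denominators of the other Fourier coefficients is the method of Serre \cite{Se} and of Deligne and Ribet \cite{DR}. The use of a prime $\ell\equiv\pm3$ mod $8$ to minimize the power of $2$ in the order of a finite classical group is due to Minkowski. Sturm's bound is used as in \cite{KO}.

In Sect.\ \ref{setupsec} we introduce the groups and recall the mass formula. In Sect.\ \ref{localsec} we define the local function at $\ell$ and compute the size of its support. Sect.\ \ref{modularsec} treats the global integral and contains the proof of Theorem 1. In Sect.\ \ref{specialsec} we relate $v(\zeta_F(-1))$ to $2$-regularity and deduce Theorems 2 and 3.

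\section{General setup}\label{setupsec}
We fix an integer $n\geq2$. The ring of finite adeles of $\Q$ is denoted by $\A$, and for a lattice $\Lambda$ we put $\hat\Lambda=\Lambda\otimes\hat\Z$. A prime of a number field is called \emph{dyadic} if it divides $2$.

\subsection{The unitary group}
Let $B=\Q+\Q i+\Q j+\Q ij$ with $i^2=j^2=-1$ and $ij=-ji$. This algebra is ramified at $2$ and $\infty$. Let $x\mapsto\bar x$ be its canonical involution, and let $\OO$ be the maximal order of Hurwitz quaternions. For $X\in M_n(B)$ put $X^*={}^t\bar X$. We define an algebraic group $G$ and a vector space $J$ over $\Q$ by
$$
 G(\Q)=\{g\in M_n(B):\:g^*g=1\},\qquad J(\Q)=\{X\in M_n(B):\:X^*=X\}.
$$
The group $G(\R)$ is compact, and $J$ has dimension $d=n(2n-1)$. Let
$$
 K=G(\A)\cap M_n(\hat\OO),\qquad J(\Z)=J(\Q)\cap M_n(\OO).
$$
The group $G$ acts on $J$ by conjugation, and $K$ preserves $J(\hat\Z)$. The action preserves the positive definite quadratic form
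\begin{equation}\label{Qdefeq}
 Q(X)=\tr(X^2)=\sum_ax_{aa}^2+2\sum_{a<b}x_{ab}\bar x_{ab},
\end{equation}
which is half of the reduced trace of $X^2$. We compute levels and determinants of lattices with respect to the bilinear form $Q(X+Y)-Q(X)-Q(Y)$. The lattice $\Z$ with the form $x^2$ has level $4$ and determinant $2$. The lattice $\OO$ with the form $x\bar x$ is the root lattice $D_4$, so that $\OO$ with the form $2x\bar x$ has level $4$ and determinant $64$. Hence, by (\ref{Qdefeq}),
\begin{equation}\label{leveleq}
 J(\Z)\text{ has level }4\text{ and determinant }2^n\cdot64^{n(n-1)/2}.
\end{equation}

\subsection{Masses}
Let $H$ be a semisimple group over $\Q$ with $H(\R)$ compact, and let $U$ be a compact-open subgroup of $H(\A)$. We put
$$
 \mass(H,U)=\sum_{h\in H(\Q)\backslash H(\A)/U}\frac1{|H(\Q)\cap hUh^{-1}|}.
$$
This finite sum is the volume of $H(\Q)\backslash H(\A)$ for the Haar measure in which $U$ has volume $1$. Therefore, for an open subgroup $U'$ of $U$,
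\begin{equation}\label{massindexeq}
 \mass(H,U')=(U:U')\,\mass(H,U).
\end{equation}
The following formula is due to Eichler for $m=1$. For the other cases see \cite{HI} and \cite{Sh}.

\begin{theorem}\label{masstheorem}
 Let $D$ be a totally definite quaternion algebra over a totally real field $F$, and let $\MM$ be a maximal order of $D$. Let $H$ be the unitary group of the hermitian form $\sum\bar x_ax_a$ on $D^m$, considered as a group over $\Q$, and let $U$ be the stabilizer of $\hat\MM^m$. Then
 $$
  \mass(H,U)=\prod_{j=1}^m\Big(\frac{|\zeta_F(1-2j)|}{2^{[F:\Q]}}\prod_\p\big((N\p)^j+(-1)^j\big)\Big),
 $$
 where $\p$ runs through the finite primes of $F$ that ramify in $D$.
\end{theorem}

We have $\zeta(1-2j)=-B_{2j}/2j$, and the Bernoulli number $B_{2j}$ has valuation $-1$ by the theorem of von Staudt and Clausen. Thus
\begin{equation}\label{riemannvaluationeq}
 v(\zeta(1-2j))=-2-v(j).
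\end{equation}
Since the numbers $2^j+(-1)^j$ are odd, Theorem \ref{masstheorem} gives
\begin{equation}\label{massvaluationeq}
 v(\mass(G,K))=-\sum_{j=1}^n\big(3+v(j)\big).
\end{equation}

\subsection{Centralizers}
For $X\in J(\Q)$ let $G_X$ be the centralizer of $X$ in $G$.

\begin{lemma}\label{centralizerlemma}
 Let $X\in J(\Q)$, and assume that $F=\Q[X]$ is a field of degree $n$.
 \begin{enumerate}
  \item The field $F$ is totally real, and $Q(X)=\tr_{F/\Q}(X^2)$.
  \item For every $g\in G(\A)$, the number $\mass\big(G_X,\,G_X(\A)\cap gKg^{-1}\big)$ is a positive integral multiple of $2^{-n}|\zeta_F(-1)|$.
 \end{enumerate}
\end{lemma}
{\bf Proof.} i) The element $X$ acts as a self-adjoint operator on the euclidean space $(B\otimes\R)^n$. Hence its minimal polynomial has only real roots. The algebra $M_n(B)$ has degree $2n$, so that its reduced trace restricts to $2\,\tr_{F/\Q}$ on $F$.

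ii) Let $D$ be the centralizer of $F$ in $M_n(B)$. By the double centralizer theorem, $D$ is a quaternion algebra over $F$ in the Brauer class of $B\otimes F$. In particular, $D$ is totally definite. The involution $*$ preserves $D$ and is trivial on $F$. We claim that it is the canonical involution of $D$. Otherwise it is of orthogonal type, its fixed space has dimension $3$ over $F$, and this space contains a pure quaternion $y\neq0$. Then $y\in J(\Q)$, and $y^2$ is a totally negative element of $F$. This contradicts $Q(y)>0$, and proves the claim.

It follows that $G_X$ is the group of elements of reduced norm $1$ in $D$. The ring $D\cap gM_n(\hat\OO)g^{-1}$ is a $\Z$-order of $D$, and is therefore contained in a maximal order $\MM$. Hence $G_X(\A)\cap gKg^{-1}$ is an open subgroup of the stabilizer of $\hat\MM$. Now apply (\ref{massindexeq}) and the case $m=1$ of Theorem \ref{masstheorem}.\qed

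\section{Local theory}\label{localsec}
In this section $\ell\equiv\pm3$ mod $8$ is a prime, and $E$ is an extension of $\Q_\ell$ of degree $n$, with ring of integers $\OF_E$ and residue degree $f$. We attach to $E$ an orbit in $J(\Z/\ell^m)$ and compute the power of $2$ in its cardinality.

\subsection{The orbit $\Omega$}\label{orbitsec}
Since $\ell$ is odd, we have $\OO\otimes\Z_\ell\cong M_2(\Z_\ell)$, and the canonical involution becomes the adjoint with respect to the standard alternating form on $\Z_\ell^2$. Hence we may identify $M_n(\OO\otimes\Z_\ell)$ with the endomorphism ring of a free $\Z_\ell$-module $W$ of rank $2n$, in such a way that $*$ is the adjoint for a unimodular alternating form on $W$. The $\ell$-component of $K$ is then $\SSp_{2n}(\Z_\ell)$, and $J(\Z_\ell)$ is the module of self-adjoint endomorphisms. It is a direct summand of ${\rm End}(W)$.

Let $A$ be the Gram matrix of the alternating form. For $X\in J(\Z_\ell)$ the matrix $AX$ is alternating, and
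$$
 P_X(T)={\rm Pf}(AT-AX)/{\rm Pf}(A)
$$
is a monic polynomial of degree $n$ with $P_X(X)=0$; see \cite[Proposition 2.9]{KMRT}. Its coefficients are polynomials over $\Z_\ell$ in the entries of $X$, and they are invariant under conjugation by $\SSp_{2n}(\Z_\ell)$.

All unimodular alternating forms of rank $2n$ over $\Z_\ell$ are isomorphic. We may therefore take
\begin{equation}\label{Wmodeleq}
 W=\OF_E^2,\qquad\langle x,y\rangle=\tr_{E/\Q_\ell}\big(\delta^{-1}(x_1y_2-x_2y_1)\big),
\end{equation}
where $\delta$ generates the different of $E$. Choose $\alpha$ with $\OF_E=\Z_\ell[\alpha]$, and let $X_0$ be multiplication by $\alpha$ on $W$. Then $X_0\in J(\Z_\ell)$, and $P_{X_0}$ is the minimal polynomial of $\alpha$. By Krasner's lemma, there is a power $N=\ell^m$, $m\geq1$, with the following property.
\begin{description}
 \item[(K)] If $P\in\Z_\ell[T]$ is monic of degree $n$ and $P\equiv P_{X_0}$ mod $N$, then $\Q_\ell[T]/(P)\cong E$.
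\end{description}
We fix such an $N$, and let
$$
 \Omega\subset J(\Z/N)=J(\Z_\ell)/NJ(\Z_\ell)
$$
be the orbit of the class of $X_0$ under $\SSp_{2n}(\Z_\ell)$. If $X\in J(\Z_\ell)$ reduces to an element of $\Omega$, then $P_X\equiv P_{X_0}$ mod $N$. Since $P_X(X)=0$, it follows from (K) that
\begin{equation}\label{localfieldeq}
 \Q_\ell[X]\cong E\qquad\text{whenever }X\bmod N\text{ lies in }\Omega.
\end{equation}

{\bf Remark:} Assume that $\ell\nmid n$ and $E=\Q_\ell(\alpha)$ with $\alpha^n=\ell$. Then (K) holds with $N=\ell^2$. Indeed, a polynomial $P\equiv T^n-\ell$ mod $\ell^2$ is Eisenstein, and a root $\beta$ of $P$ satisfies $\beta^n=\ell u$ with $u\in1+\ell\Z_\ell[\beta]$. By Hensel's lemma, $u$ is an $n$-th power in $\Q_\ell(\beta)$.

\subsection{Volume computation}
\begin{lemma}\label{orbitlemma}
 We have
 $$
  v(|\Omega|)=\sum_{j=1}^n\big(3+v(j)\big)-\big(3+v(f)\big).
 $$
\end{lemma}
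{\bf Proof.} The group $\SSp_{2n}(\Z_\ell)$ acts on $\Omega$ through its quotient $\SSp_{2n}(\Z/N)$. An automorphism $g$ of $W/NW$ commutes with $X_0$ if and only if it is linear over $\OF_E/N$, since $\OF_E=\Z_\ell[\alpha]$. Let $\det(g)\in\OF_E/N$ be the determinant of such a $g$. By (\ref{Wmodeleq}), the map $g$ preserves the alternating form if and only if
$$
 \tr_{E/\Q_\ell}\big(\delta^{-1}(\det(g)-1)y\big)\equiv0\mod N\qquad\text{for all }y\in\OF_E,
$$
i.e., if and only if $\det(g)=1$. Hence
$$
 |\Omega|=\frac{|\SSp_{2n}(\Z/N)|}{|\SL_2(\OF_E/N)|}.
$$
Up to powers of $\ell$, the numerator is $\prod_{j=1}^n(\ell^{2j}-1)$ and the denominator is $\ell^{2f}-1$. Since $\ell\equiv\pm3$ mod $8$, we have $v(\ell^2-1)=3$, and therefore $v(\ell^{2j}-1)=3+v(j)$ for all $j\geq1$. This gives the formula.\qed

\vspace{2ex}
Comparing Lemma \ref{orbitlemma} with (\ref{massvaluationeq}), we see that the sums over $j$ cancel:
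\begin{equation}\label{cancellationeq}
 v\big(|\Omega|\,\mass(G,K)\big)=-3-v(f).
\end{equation}

\section{Modular forms}\label{modularsec}
We keep the notations $\ell$, $E$, $f$, $N$ and $\Omega$ of the previous section. For $z$ in the upper half plane we write $q=e^{2\pi iz}$.

\subsection{The global integral}
Let $\Phi$ be the characteristic function of the set of all $X\in J(\hat\Z)$ whose class modulo $N$ lies in $\Omega$. It is invariant under conjugation by $K$. We define $\Theta(z)=\sum a(t)q^t$ by (\ref{introintegraleq}), where $K$ has volume $1$. Write
$$
 G(\A)=\bigsqcup_{i=1}^hG(\Q)g_iK,\qquad\Gamma_i=G(\Q)\cap g_iKg_i^{-1},\qquad J_i=J(\Q)\cap g_iJ(\hat\Z)g_i^{-1}.
$$
Then
\begin{equation}\label{thetasumeq}
 \Theta(z)=\sum_{i=1}^h\frac1{|\Gamma_i|}\sum_{X\in J_i}\Phi(g_i^{-1}Xg_i)\,q^{Q(X)}.
\end{equation}
Each $J_i$ is a quadratic lattice in the genus of $J(\Z)$, and the non-zero terms of the inner sum fill out exactly $|\Omega|$ cosets of $NJ_i$. In particular, $t$ runs through non-negative integers, and the $a(t)$ are rational numbers with bounded denominators.

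\begin{lemma}\label{unfoldinglemma}
 Each $a(t)$ is a finite sum of numbers $2^{-n}|\zeta_F(-1)|$, possibly empty and possibly with repetitions. Every field $F$ occurring in this sum is totally real, satisfies $F\otimes\Q_\ell\cong E$, and is generated by an algebraic integer $\beta$ with $\tr_{F/\Q}(\beta^2)=t$.
\end{lemma}
{\bf Proof.} For $X\in J(\Q)$ let $Y_X=\{g\in G(\A):\:\Phi(g^{-1}Xg)=1\}$. Unfolding (\ref{introintegraleq}), we get
\begin{equation}\label{unfoldingeq}
 a(t)=\sum_X{\rm vol}\big(G_X(\Q)\backslash Y_X\big),
\end{equation}
where $X$ runs through representatives for the $G(\Q)$-orbits with $Q(X)=t$ and $Y_X\neq\emptyset$. Each such orbit meets one of the lattices $J_i$. Hence there are only finitely many of them, and $X$ is integral over $\Z$. By (\ref{localfieldeq}) we have $\Q[X]\otimes\Q_\ell\cong E$. Thus $F=\Q[X]$ is a field of degree $n$, and Lemma \ref{centralizerlemma} applies.

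The set $Y_X$ is a union of double cosets $G_X(\A)gK$. Fix one of them, and let $U=G_X(\A)\cap gKg^{-1}$. The map $y\mapsto yg$ induces a bijection
$$
 G_X(\Q)\backslash G_X(\A)/U\longrightarrow G_X(\Q)\backslash G_X(\A)gK/K,
$$
and $G_X(\Q)\cap yUy^{-1}=G_X(\Q)\cap ygK(yg)^{-1}$. The contribution of this double coset to (\ref{unfoldingeq}) is therefore $\mass(G_X,U)$. By Lemma \ref{centralizerlemma} ii), this is a positive integral multiple of $2^{-n}|\zeta_F(-1)|$. Since $a(t)$ is finite and $\zeta_F(-1)\neq0$, only finitely many double cosets occur.\qed

\subsection{The constant term at the cusp $1/4$}
It is convenient to work in even integral weight. Choose $r\in\{0,1,2,3\}$ such that $d+r$ is divisible by $4$, and put $\kappa=(d+r)/2$. Then $\kappa\leq n^2$. Let
$$
 \Psi(z)=\Theta(z)\,\vartheta(z)^r,\qquad\text{where }\vartheta(z)=\sum_{y\in\Z}q^{y^2}.
$$
Let
$$
 \Gamma=\{\mat{a}{b}{c}{*}\in\Gamma_0(4N^2):\:a\equiv1\bmod N\},\qquad\gamma=\mat{1}{0}{4}{1}.
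$$
The index of $\Gamma$ in $\SL_2(\Z)$ is $6N^3(1-\ell^{-2})$.

\begin{lemma}\label{constanttermlemma}
 The function $\Psi$ is a modular form of weight $\kappa$ for $\Gamma$. The constant term of $\Psi|\gamma$ is
 $$
  N^{-d}\,|\Omega|\,\mass(G,K).
 $$
\end{lemma}
{\bf Proof.} Let $\Lambda_i=J_i\oplus\Z^r$, and extend $Q$ to $\Lambda_i$ by the sum of $r$ squares. This lattice has rank $2\kappa$. Since $n+r\equiv d+r\equiv0$ mod $2$, it follows from (\ref{leveleq}) that $\Lambda_i$ has level $4$ and square determinant. For $x_0\in\Lambda_i$ put
$$
 \theta_i(z)=\sum_{x\in\Lambda_i}q^{Q(x)},\qquad\theta_{i,x_0}(z)=\sum_{x\in x_0+N\Lambda_i}q^{Q(x)}.
$$
We apply the transformation formula for theta series (see \cite[\S4.9]{Mi}) to $\Lambda_i$ and to $N\Lambda_i$. The character in this formula is trivial, because $\kappa$ is even and the determinants are squares. We find that $\theta_i$ is a modular form of weight $\kappa$ for $\Gamma_0(4)$, and that
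$$
 \theta_{i,x_0}\big|\mat{a}{b}{c}{*}=e^{2\pi iabQ(x_0)}\,\theta_{i,ax_0}\qquad\text{for }\mat{a}{b}{c}{*}\in\Gamma_0(4N^2).
$$
As $Q(x_0)\in\Z$, the function $\theta_{i,x_0}$ is a modular form for $\Gamma$. By (\ref{thetasumeq}),
\begin{equation}\label{Psisumeq}
 \Psi=\sum_{i=1}^h\frac1{|\Gamma_i|}\sum_{x_0}\theta_{i,x_0},
\end{equation}
where $x_0$ runs through $N^r|\Omega|$ classes of $\Lambda_i/N\Lambda_i$. This proves the first assertion.

For any modular form $\varphi$ of weight $\kappa$, the constant term of $\varphi|\gamma$ is equal to $\lim_{y\to0}y^\kappa\varphi(\frac14+iy)$, up to a non-zero factor depending only on $\kappa$. The number $e^{2\pi iQ(x)/4}$ depends only on the class of $x$ modulo $4\Lambda_i$. Since $N$ is odd, each such class meets $x_0+N\Lambda_i$ in exactly one class modulo $4N\Lambda_i$. Comparing the sums of $y^\kappa e^{-2\pi yQ(x)}$ over these classes with the corresponding integral, we obtain
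$$
 \lim_{y\to0}y^\kappa\theta_{i,x_0}(\tfrac14+iy)=N^{-2\kappa}\lim_{y\to0}y^\kappa\theta_i(\tfrac14+iy).
$$
But $\theta_i|\gamma=\theta_i$ has constant term $1$. Hence $\theta_{i,x_0}|\gamma$ has constant term $N^{-2\kappa}=N^{-d-r}$. The second assertion now follows from (\ref{Psisumeq}).\qed

\subsection{Integrality at the prime $2$}
We extend $v$ to $\bar\Q\subset\C$, and call an algebraic number \emph{$v$-integral} if its valuation is non-negative. The $q$-expansion principle (see \cite[\S1.6]{Ka}) says the following. Let $M\geq3$, and let $R$ be a subring of $\C$ containing $1/M$ and $e^{2\pi i/M}$. If a modular form $\varphi$ for $\Gamma(M)$ has Fourier coefficients in $R$, then so does $\varphi|\sigma$ for every $\sigma\in\SL_2(\Z)$. We cannot apply this to $\Psi$ directly, because the level of $\Psi$ is even. We shall remove the factor $4$ from the level by taking a trace, as in \cite[\S3]{Se}.

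\begin{lemma}\label{integralitylemma}
 Let $M\geq3$ be odd. Let $\varphi$ be a modular form for $\Gamma_0(4)\cap\Gamma(M)$ whose Fourier coefficients are rational and $v$-integral. Then the constant term of $\varphi|\gamma$ is $v$-integral.
\end{lemma}
{\bf Proof.} Let $E_4=1+240\sum\sigma_3(t)q^t$, and put
$$
 \eta(z)=\big(E_4(z)-16E_4(2z)\big)\big(E_4(2z)-16E_4(4z)\big).
$$
This is a modular form of weight $8$ for $\Gamma_0(4)$, with integral coefficients and constant term $225$. Let $\sigma\in\SL_2(\Z)$ have lower left entry $c$. For $s\in\{1,2,4\}$ we have
$$
 E_4(sz)\big|\sigma=\Big(\frac{\gcd(s,c)}s\Big)^4(1+240A_s),
$$
where $A_s$ is a power series in $q^{1/4}$ without constant term whose coefficients are algebraic integers. If $c$ is odd, then the two factors of $\eta|\sigma$ are $240(A_1-A_2)$ and $15(A_2-A_4)$. If $c\equiv2$ mod $4$, then the first factor has integral coefficients and the second factor is $240(A_2-A_4)$. Thus, for $\sigma\notin\Gamma_0(4)$,
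\begin{equation}\label{etaeq}
 \eta|\sigma\text{ has constant term }0,\text{ and all its coefficients have valuation at least }4.
\end{equation}
Let $\sigma_1=1,\sigma_2,\ldots,\sigma_6$ be representatives for $(\Gamma_0(4)\cap\Gamma(M))\backslash\Gamma(M)$. For a positive integer $b$, the function
$$
 \varphi_b=\sum_{j=1}^6(\varphi\eta^b)|\sigma_j
$$
is a modular form for $\Gamma(M)$. Each $\varphi|\sigma_j$ is a modular form for $\Gamma(4M)$ with coefficients in a cyclotomic field, and hence its coefficients have bounded denominators. By (\ref{etaeq}), the terms with $j\geq2$ have $v$-integral coefficients once $b$ is large enough. The term with $j=1$ has $v$-integral coefficients by hypothesis. By the $q$-expansion principle, $\varphi_b|\gamma$ has $v$-integral coefficients for such $b$.

For $j\geq2$ we have $\sigma_j\gamma\notin\Gamma_0(4)$, so that $(\varphi\eta^b)|\sigma_j\gamma$ has constant term $0$ by (\ref{etaeq}). Since $\eta|\gamma=\eta$, the constant term of $\varphi_b|\gamma$ is $225^b$ times the constant term of $\varphi|\gamma$. As $225$ is odd, we are done.\qed

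\subsection{A coefficient with large denominator}
The following theorem, together with Lemma \ref{unfoldinglemma}, gives Theorem 1 of the introduction.

\begin{theorem}\label{thetatheorem}
 There exists an integer $t\leq n^2N^3/2$ with $v(a(t))\leq-3-v(f)$.
\end{theorem}
{\bf Proof.} By Lemma \ref{constanttermlemma} we have $\Theta\neq0$. Since the $a(t)$ have bounded denominators, the minimum $\mu$ of the numbers $v(a(t))$ exists. We have $\vartheta\equiv1$ mod $2$. Hence $2^{-\mu}\Psi$ has rational, $v$-integral coefficients, and
\begin{equation}\label{congruenceeq}
 2^{-\mu}\Psi\equiv2^{-\mu}\Theta\not\equiv0\mod2.
\end{equation}
The group $\Gamma$ contains $\Gamma_0(4)\cap\Gamma(N^2)$. By Lemma \ref{integralitylemma}, the constant term of $\Psi|\gamma$ has valuation at least $\mu$. By Lemma \ref{constanttermlemma} and (\ref{cancellationeq}), this valuation is $-3-v(f)$. Therefore $\mu\leq-3-v(f)$.

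By Sturm's theorem \cite{St}, a modular form of weight $\kappa$ for $\Gamma$ that is non-zero modulo $2$ has a coefficient of index at most $\kappa\,(\SL_2(\Z):\Gamma)/12$ that is non-zero modulo $2$. This bound is at most $n^2N^3/2$. In view of (\ref{congruenceeq}), we get $v(a(t))=\mu$ for some $t\leq n^2N^3/2$.\qed

\section{The special value}\label{specialsec}
It remains to show that the denominator in Theorem \ref{thetatheorem} can only come from a $2$-regular field.

\subsection{A criterion for $2$-regularity}
Let $F$ be a totally real field of degree $n$. Let $\Q_\infty$ be the cyclotomic $\Z_2$-extension of $\Q$, and define $e=e(F)$ by
$$
 [F\cap\Q_\infty:\Q]=2^e.
$$
Let $L=F(\sqrt{-1})$, and let $\omega$ be the quadratic character of $L/F$. Let $\mu_L$ be the group of roots of unity in $L$. Its order $w$ satisfies $v(w)=e+2$. Let $S$ be the set of archimedean and dyadic places, of $F$ or of $L$. We write $\OF_{F,S}^\times$, $\Cl_{F,S}$ and $h_{F,S}$ for the group of $S$-units, the $S$-class group and its order, and similarly for $L$. By class field theory, $F$ is $2$-regular if and only if
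\begin{description}
 \item[(R)] $F$ has a single dyadic prime $\p$, and $F$ has no quadratic extension that is unramified at all odd primes and in which $\p$ splits.
\end{description}
No condition is imposed at the archimedean places in (R).

Let $L_S(s,\omega^k)$ be the $L$-function of $\omega^k$ with the Euler factors at the dyadic primes removed. We use the following theorem of Deligne and Ribet; see \cite[\S8]{DR} and \cite[\S4]{Ri}. The factor $2^n$ in it is the additional divisibility that is special to the prime $2$.

\begin{theorem}\label{DRtheorem}
 Let $u=1+2^{e+2}$. There is a power series $\mathcal G\in\Z_2[[T]]$ such that
 $$
  L_S(1-k,\omega^k)=2^n\,\frac{\mathcal G(u^k-1)}{u^k-1}\qquad\text{for all integers }k\geq1.
 $$
\end{theorem}

The value at $k=1$ is given by a class number formula. The computation is the usual one for quadratic extensions; compare \cite[Chapter IV, \S5]{Ta}.

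\begin{lemma}\label{classnumberlemma}
 If some dyadic prime of $F$ splits in $L$, then $L_S(0,\omega)=0$. Otherwise, the natural map $\Cl_{F,S}\rightarrow\Cl_{L,S}$ is injective, and
 $$
  L_S(0,\omega)=\frac{2^{n+g-1}}w\cdot\frac{h_{L,S}}{h_{F,S}},
 $$
 where $g$ is the number of dyadic primes of $F$.
\end{lemma}
{\bf Proof.} A split prime contributes the factor $1-\omega(\p)=0$. Assume now that no dyadic prime splits. Then $F$ and $L$ both have $n+g$ places in $S$. An $S$-unit $x$ of $L$ with $x\bar x=1$ has absolute value $1$ at every place, and is therefore a root of unity. Hence there is a homomorphism
\begin{equation}\label{unitmapeq}
 \OF_{L,S}^\times\longrightarrow\mu_L,\qquad x\longmapsto x/\bar x,
\end{equation}
with kernel $\OF_{F,S}^\times$. It maps $\mu_L$ onto $\mu_L^2$. If $\xi$ generates the $2$-part of $\mu_L$, then $1+\xi$ is an $S$-unit with image $\xi$. Thus (\ref{unitmapeq}) is surjective, and $\mu_L\OF_{F,S}^\times$ has index $2$ in $\OF_{L,S}^\times$.

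Let $\mathfrak a$ be an ideal of $\OF_F[\frac12]$ that acquires a generator $x$ in $L$. Then $x/\bar x$ is an $S$-unit of norm $1$, so that $x/\bar x=y/\bar y$ with $y\in\OF_{L,S}^\times$. The element $x/y$ lies in $F$ and generates $\mathfrak a$. This proves the injectivity.

All local degrees of $L/F$ at places in $S$ are equal to $2$. Taking the above index into account, the $S$-regulators are related by $R_{L,S}=2^{n+g-2}R_{F,S}$. The leading coefficients at $s=0$ of the zeta functions of $L$ and $F$, with the dyadic Euler factors removed, are $-h_{L,S}R_{L,S}/w$ and $-h_{F,S}R_{F,S}/2$. Both functions vanish to order $n+g-1$, and their quotient is $L_S(s,\omega)$. This gives the formula.\qed

\vspace{2ex}
In the next proposition, the implication iii) $\Rightarrow$ i) is a known case of the $2$-part of the Birch--Tate conjecture; see \cite{Ko}. It is the converse that we need.

\begin{proposition}\label{criterionprop}
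 Let $F$ be a totally real field of degree $n$, and let $e=e(F)$. Then $v(\zeta_F(-1))\geq n-3-e$, and the following statements are equivalent.
 \begin{enumerate}
  \item $v(\zeta_F(-1))=n-3-e$.
  \item $v(\zeta_F(1-k))=n-2-e-v(k)$ for all even $k\geq2$.
  \item $F$ is $2$-regular.
 \end{enumerate}
\end{proposition}
{\bf Proof.} We have $v(u^k-1)=e+2+v(k)$. For even $k\geq2$, the Euler factors $1-(N\p)^{k-1}$ at the dyadic primes are odd. Hence, by Theorem \ref{DRtheorem},
$$
 v(\zeta_F(1-k))=n-2-e-v(k)+v\big(\mathcal G(u^k-1)\big).
$$
This proves the inequality. Since $\mathcal G(u^k-1)\equiv\mathcal G(0)$ mod $2$ for all $k\geq1$, each of i) and ii) is equivalent to $\mathcal G(0)\in\Z_2^\times$. Taking $k=1$, we see that they are also equivalent to $v(L_S(0,\omega))=n-2-e$. By Lemma \ref{classnumberlemma}, and since $v(w)=e+2$, this last equality is equivalent to the following condition.
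\begin{description}
 \item[(R$'$)] $F$ has a single dyadic prime $\p$, it does not split in $L$, and the integer $h_{L,S}/h_{F,S}$ is odd.
\end{description}
We have to show that (R) and (R$'$) are equivalent.

Assume (R$'$). The injection $\Cl_{F,S}\rightarrow\Cl_{L,S}$ is then bijective on $2$-parts. The norm map $\Cl_{L,S}\rightarrow\Cl_{F,S}$ is surjective, because $L/F$ ramifies at the archimedean places. The composition of these two maps is the squaring map. Hence squaring is surjective on the $2$-part of $\Cl_{F,S}$, which must therefore be trivial. It follows that $h_{L,S}$ is odd. Let $F'$ be a quadratic extension of $F$ that is unramified at all odd primes and in which $\p$ splits. Then $F'\neq L$, and $F'L/L$ is an unramified quadratic extension in which the dyadic prime splits. This is impossible, since $h_{L,S}$ is odd. Thus (R) holds.

Conversely, assume (R). Since $L/F$ is unramified at all odd primes, $\p$ does not split in $L$. Suppose that $h_{L,S}$ is even. The group ${\rm Gal}(L/F)$ has order $2$, so it fixes a non-zero element of ${\rm Hom}(\Cl_{L,S},\Z/2)$. The corresponding quadratic extension $L'/L$ is unramified and split at the dyadic prime. It is Galois of degree $4$ over $F$, and hence abelian over $F$. The decomposition group of $\p$ in $L'/F$ has order $2$, and its fixed field contradicts (R). Hence $h_{L,S}$ is odd, and (R$'$) holds.\qed

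\subsection{Main global theorem}
\begin{theorem}\label{maintheorem}
 Let $\ell\equiv\pm3$ mod $8$ be a prime, and let $E$ be an extension of $\Q_\ell$ of degree $n\geq2$. Then there exists a totally real $2$-regular field $F$ with $F\otimes\Q_\ell\cong E$. If $N$ satisfies condition {\rm(K)} of Sect.\ \ref{orbitsec}, then $F$ can be chosen with discriminant at most $(n^2N^3)^{n(n-1)/2}$.
\end{theorem}
{\bf Proof.} Let $t$ be as in Theorem \ref{thetatheorem}, and write $a(t)$ as in Lemma \ref{unfoldinglemma}. At least one term of this sum has valuation at most $v(a(t))$. Hence there is a totally real field $F=\Q(\beta)$ with $F\otimes\Q_\ell\cong E$, where $\beta$ is an algebraic integer with $\tr_{F/\Q}(\beta^2)=t$, such that
\begin{equation}\label{upperboundeq}
 v(\zeta_F(-1))\leq n-3-v(f).
\end{equation}
Since $\ell\equiv\pm3$ mod $8$, the prime $\ell$ generates $\Z_2^\times/\{\pm1\}$ topologically, and is therefore inert in $\Q_\infty$. It follows that $E$ contains an unramified extension of $\Q_\ell$ of degree $2^{e(F)}$. Thus $e(F)\leq v(f)$, and (\ref{upperboundeq}) implies $v(\zeta_F(-1))\leq n-3-e(F)$. By Proposition \ref{criterionprop} we have equality, and $F$ is $2$-regular.

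The conjugates $\beta_1,\ldots,\beta_n$ of $\beta$ are real, and for $a\neq b$ they satisfy
$$
 (\beta_a-\beta_b)^2\leq2(\beta_a^2+\beta_b^2)\leq2t\leq n^2N^3.
$$
The discriminant of $F$ divides $\prod_{a<b}(\beta_a-\beta_b)^2$. This gives the bound.\qed

\vspace{2ex}
For $E=\Q_\ell$ we can take $F=\Q$, so that Theorem 2 is proved. We now apply Theorem \ref{maintheorem} to totally ramified extensions.

\begin{theorem}\label{specialvaluetheorem}
 Let $n\geq2$. For every prime $\ell\equiv\pm3$ mod $8$ not dividing $n$ there exists a totally real $2$-regular field $F$ of degree $n$ and discriminant at most $(n\ell^3)^{n(n-1)}$, in which $\ell$ is totally ramified, and for which
 \begin{equation}\label{specialvalueeq}
  \frac{\zeta_F(1-k)}{2^{n-1}\zeta(1-k)}\in\Z_2^\times\qquad\text{for all even }k\geq2.
 \end{equation}
 For large $x$, the number of totally real $2$-regular fields of degree $n$ and discriminant at most $x$ that satisfy (\ref{specialvalueeq}) is $\gg_nx^{1/(3n(n-1))}/\log x$.
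\end{theorem}
{\bf Proof.} Take $E=\Q_\ell(\ell^{1/n})$ in Theorem \ref{maintheorem}. By the remark in Sect.\ \ref{orbitsec} we may choose $N=\ell^2$, which gives the bound for the discriminant. Since $f=1$, we have $e(F)=0$. By Proposition \ref{criterionprop} and (\ref{riemannvaluationeq}),
$$
 v(\zeta_F(1-k))=n-2-v(k)=n-1+v(\zeta(1-k))
$$
for all even $k\geq2$. This is (\ref{specialvalueeq}).

Define $y$ by $(ny^3)^{n(n-1)}=x$. For large $x$ there are $\gg y/\log y$ primes $\ell\equiv\pm3$ mod $8$ with $y/2<\ell\leq y$, and none of them divides $n$. Each of them yields a field of discriminant at most $x$ in which it ramifies. A single such field is ramified at no more than $\log x/\log(y/2)\ll_n1$ of these primes. The lower bound follows.\qed

\subsection{Other signatures}
\begin{corollary}\label{signaturecorollary}
 Let $r_1,r_2\geq0$ be integers with $r_1+2r_2\geq2$. Then there are infinitely many $2$-regular number fields with $r_1$ real and $r_2$ complex places.
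\end{corollary}
{\bf Proof.} For $r_2=0$ this is Theorem \ref{specialvaluetheorem}. Let us call a number field \emph{good} if it has a single dyadic prime and odd narrow class number. Good fields are $2$-regular. Let $n=r_1+2r_2$. If $n$ is odd and $r_2\geq1$, then \cite[Theorem 4(b)]{HSV} provides infinitely many fields of the given signature with odd narrow class number and with any prescribed \'etale algebra as their completion at $2$. Taking this algebra to be a field, we obtain infinitely many good fields.

For even $n$ we use genus theory, as in \cite{Be}. Let $F_0$ be a good totally real field with dyadic prime $\p$. Let $\epsilon$ be a unit at $\p$ whose square root generates the unramified quadratic extension of the completion. By Dirichlet's theorem for ray classes, there are infinitely many prime ideals of $F_0$ with a generator $\pi\equiv\epsilon$ mod $8$ that has prescribed signs at the real places. Let $F_1=F_0(\sqrt\pi)$. Then $\p$ is inert in $F_1$, and $(\pi)$ is the only finite prime that ramifies in $F_1/F_0$. Suppose that $F_1$ has even narrow class number. As in the proof of Proposition \ref{criterionprop}, there is then a quadratic extension of $F_1$, unramified at all finite primes, which is abelian over $F_0$. The inertia field of $(\pi)$ in it is a quadratic extension of $F_0$ unramified at all finite primes. This is a contradiction, and hence $F_1$ is good.

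A $2$-regular field of odd degree is good, because an odd power of its dyadic prime is generated by the totally positive element $2$. Starting from $\Q$ or from a field of odd degree given by Theorem \ref{specialvaluetheorem}, and applying the above construction repeatedly with $\pi$ totally positive, we obtain a good totally real field $F_0$ of degree $n/2$. We apply the construction once more, with $\pi$ negative at exactly $r_2$ real places. This gives infinitely many good fields of signature $(r_1,r_2)$.\qed

\vspace{2ex}
It would be of interest to prescribe the completion of $F$ at $2$, or at more than one odd prime. The argument above does not allow this. An orbit condition of the kind used in Sect.\ \ref{orbitsec} at a second odd prime multiplies the constant term in Lemma \ref{constanttermlemma} by a further positive power of $2$, and (\ref{upperboundeq}) no longer follows.

\end{document}
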